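\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\LL{{\mathbb L}}
\newcommand\Ql{\overline{\mathbb Q}_\ell}
\newcommand\Qp{\overline{\mathbb Q}_p}
\newcommand\Fp{\overline{\mathbb F}_p}
\newcommand\cE{{\cal E}}
\newcommand\cM{{\cal M}}
\newcommand\cO{{\cal O}}
\newcommand\cP{{\cal P}}
\newcommand\cX{{\cal X}}
\newcommand\gr{{\rm gr}}
\newcommand\rk{{\rm rk}}
\newcommand\qed{\hfill$\square$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{stz}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{kor}[thm]{Corollary}

\title{The monodromy-weight conjecture under\\ hyperplane sections, deformations and degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This article is about Deligne's monodromy-weight conjecture in unequal characteristic. Its starting point is the work of G\"ortz and Haines \cite{GH}. They computed the Jordan-H\"older series of the nearby cycles on certain Shimura varieties, deduced the $E_1$-term of the weight spectral sequence, and suggested this as a first step toward the conjecture. The difficulty which remains, for these and all other varieties, lies in the differentials. Our aim is to isolate that difficulty in a sequence of integers, and to show that these integers are governed by geometry in characteristic zero.

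Let $X$ be a smooth projective variety over $\Qp$, let $\ell\ne p$, and put $H^a(X)=H^a(X,\Ql)$. This space has a weight filtration and a monodromy operator $N$. The conjecture says that the maps
$$N^r:\gr_{a+r}H^a(X)\longrightarrow \gr_{a-r}H^a(X)\qquad(r\ge1)$$
are bijective. By hard Lefschetz and Poincar\'e duality, source and target have the same dimension. Let $\delta_a(X)$ be the sum over $r$ of the dimensions of the kernels, so that the conjecture reads $\delta_a(X)=0$.

Deligne proved the function field analogue \cite{D1}. In unequal characteristic the known cases include surfaces \cite{RZ}, \cite{dJ}, quotients of Drinfeld's upper half spaces \cite{I}, certain unitary Shimura varieties \cite{TY}, and hyper-K\"ahler varieties \cite{IZ}. Closest to our results are those of Scholze \cite{Sch} and Wear \cite{We}, who treat complete intersections in toric and in abelian varieties by tilting a perfectoid cover of the ambient space. Our main theorem needs no such structure.

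\begin{thm}\label{main}
One can attach to every smooth projective variety $X$ over $\Qp$ integers $t_a(X)\ge0$ with the following properties. Call $X$ {\em strict} if all of them vanish.
\begin{enumerate}
\item[(a)] $\delta_a(X)\le t_{a-1}(X)$. In particular, strict varieties satisfy the monodromy-weight conjecture.
\item[(b)] The $t_a$ are constant in smooth projective families over a connected base.
\item[(c)] $t_a(X)=t_{2\dim X-1-a}(X)$, and for every smooth ample divisor $D\subset X$ we have $t_a(D)=t_a(X)$ for $a<\dim D$. Thus $D$ is strict if $X$ is.
\item[(d)] Let $X$ be a smooth fiber of a projective strictly semistable degeneration over a curve over $\Qp$. If the strata of the degenerate fiber are strict, so is $X$.
\item[(e)] The $t_a$ are additive invariants of Chow motives, and products of strict varieties are strict. Curves, surfaces and varieties with a smooth projective model are strict. So is any variety with a projective strictly semistable model such that homological and numerical equivalence agree on all products of strata of its special fiber.
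\end{enumerate}
\end{thm}

Here the strata are the connected components of intersections of irreducible components. Note that (b), (c) and (d) make no reference to integral models.

\begin{kor}\label{class}
The monodromy-weight conjecture holds, for all $p$ and all $\ell\neq p$, in the smallest class of smooth projective varieties over $\Qp$ which contains those listed in (e) and is closed under
\begin{enumerate}
\item[(1)] products, projective bundles, images of surjective morphisms, and blow-ups with center in the class;
\item[(2)] smooth zero loci, of the expected dimension, of sections of ample vector bundles;
\item[(3)] smooth projective deformations;
\item[(4)] projective semistable smoothings of normal crossing varieties whose strata are in the class.
\end{enumerate}
\end{kor}

We do not prove the conjecture in general, nor for all the Shimura varieties of \cite{GH}. We also do not prove that the conjecture for $X$ implies that $X$ is strict. By (e), all varieties are strict if homological and numerical equivalence agree over $\Fp$.

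Let us describe the method. Over the complex numbers, the monodromy-weight theorem follows from positivity on the $E_1$-term \cite{GNA}. The same argument works in general if one assumes Grothendieck's standard conjectures, including the one of Hodge type \cite{BGS}, \cite{Sa}. We prove unconditionally the positivity which is needed, but in a second realization $W$ of the $E_1$-term. The integer $t_a$ is the amount by which the rank of the differential in total degree $a$ drops on passing from $\ell$-adic cohomology to $W$. (It may a priori depend on $\ell$ and on a choice made in section 3.) There are three main steps:

\smallskip
\noindent $\bullet$ Certain eigenvalues of pencils of Lefschetz operators in characteristic $p$ generate a ring with a homomorphism to $\R$; section 3.

\noindent $\bullet$ Under this homomorphism, the Hodge-Riemann inequalities hold for a class of cycles containing the inverse Lefschetz operators; section 4.

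\noindent $\bullet$ The resulting cohomology of generic fibers satisfies the hard and weak Lefschetz theorems, and its Betti numbers are deformation invariants, although it has no underlying theory of sheaves; section 5.

\section{Notation and preliminaries}

\subsection{Lefschetz operators}

Unless stated otherwise, a variety is smooth, projective and connected over an algebraically closed field. We write $H$ for cohomology with coefficients in $\Ql$, ignoring Tate twists. An algebraic class is a $\Q$-linear combination of cycle classes. We often omit pull-backs from the notation.

Let $V=\bigoplus V^j$ be a finite-dimensional graded real vector space with a perfect symmetric pairing $V^j\times V^{n-j}\to\R$, written $\int xy$. Let $L$ be a self-adjoint operator of degree one. For $2j\le n$, call $x\in V^j$ primitive if $L^{n-2j+1}x=0$. We consider the conditions
\begin{enumerate}
\item[(HL)] $L^{n-2j}:V^j\to V^{n-j}$ is bijective for $2j\le n$;
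\item[(HR)] (HL) holds, and $(-1)^j\int L^{n-2j}x^2>0$ for all primitive $x\ne0$ in $V^j$.
\end{enumerate}
Condition (HR) is open, and it persists along any connected family of operators satisfying (HL). We shall use the descent lemma of Cattani, Kaplan and Schmid; see \cite{Ca}, Theorem 3.2 and Remark 3.3.

\begin{lem}\label{descent}
Let $A,L$ be commuting operators such that $A$ and all $L+\epsilon A$ with $\epsilon>0$ satisfy {\rm (HR)}. Then $A$ satisfies {\rm (HR)} on $V/\ker L^s$, for the pairing $\int L^sxy$ and with $n-s$ in place of $n$.
\end{lem}

\subsection{Nearby cycles of motives}\label{motives}

Let $K$ be $\Q_p$, or $k(\!(t)\!)$ with $k$ algebraically closed of characteristic zero. Let $F$ be an algebraic closure of $K$, with residue field $k$. Denote by $DM$ the category of constructible motives with rational coefficients, and by $h(X)$ the cohomological motive of $X$. We use the following results of Ayoub (\cite{Ay}, \S\S10--11) and Binda, Gallauer and Vezzani (\cite{BGV}, \S4).
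\begin{enumerate}
\item[(M1)] There is an exact tensor functor $\Psi:DM(F)\to DM(k)$, with a natural nilpotent derivation $N:\Psi\to\Psi(-1)$.
\item[(M2)] The $\ell$-adic realization of $\Psi h(X)$ is the cohomology of $X$. If $K=\Q_p$, this respects weights, and $N$ gives a non-zero multiple of the monodromy operator.
\item[(M3)] Suppose $X$ has a projective strictly semistable model $\cX$ over the integers of a finite extension of $K$, with geometric special fiber $Y$. Then the fiber of $N$ on $\Psi h(X)$ is the cone of the map $h_Y(\cX)\to h(Y)$ from cohomology with supports. The induced map $h(Y)\to\Psi h(X)$ respects products and Chern classes of line bundles on $\cX$. It is an isomorphism if $Y$ is smooth.
\end{enumerate}
We call $X$ as in (M3) {\em semistable}. Every variety over $F$ has a semistable alteration (\cite{dJ}, Theorem 6.5).

We also use Bondarko's weight complex, an exact tensor functor from $DM(k)$ to the bounded homotopy category of Chow motives \cite{Bo}, \cite{Ao}. The $\ell$-adic spectral sequence of a weight complex degenerates at $E_2$, by \cite{D1}. Let $Y^{(m)}$ be the disjoint union of the $m$-fold intersections of components of $Y$. The weight complex of $h(Y)$ is
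$$h(Y^{(1)})\stackrel{\rho}{\longrightarrow}h(Y^{(2)})\longrightarrow\cdots,$$
in degrees $\ge0$. By absolute purity, that of $h_Y(\cX)$ is a twisted dual of it, in degrees $\le0$. The map between them is the correspondence $i^*i_*$ on $Y^{(1)}$ given by intersecting in $\cX$.

Since $N$ is nilpotent, $\Psi h(X)$ is a summand of the fiber of a power of $N$. So by (M3), {\em its weight complex can be built from summands of sums of twisted motives of strata of $Y$.}

\section{Eigenvalues of Lefschetz operators}

In this section and the next we work over $\Fp$, and ample classes have rational coefficients. The weak and hard Lefschetz theorems hold for $H$ \cite{D1}.

\subsection{A semifield}

\begin{Def}
Let $S$ be the set of $\lambda\in\Ql$ for which there are a variety $Y$ of some dimension $m+1$, ample classes $L_0,L_1$, and $0\ne v\in H^m(Y)$, such that
$$L_0^2v=0,\qquad L_1v=\lambda L_0v.$$
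\end{Def}

By hard Lefschetz, $0\notin S$. Clearly $1\in S$, and $S$ is stable under inversion and under multiplication by $\Q_{>0}$. Since ampleness is open, $\lambda\in S$ implies $\lambda-\epsilon\in S$ for small rational $\epsilon$.

\begin{lem}\label{cut}
Let $\dim Y=m+d$ with $d\ge1$, and let $0\ne v\in H^m(Y)$. Fix a space of divisor classes such that products of $d+1$ of them kill $v$, while products $\alpha$ of $d$ of them satisfy $\alpha v=\phi(\alpha)v'$ for a fixed $v'\neq0$. Then for ample $L_0,\dots,L_d$ in this space,
$$\phi(L_1L_2\cdots L_d)/\phi(L_0L_2\cdots L_d)\in S.$$
\end{lem}

{\em Proof.} Let $Z$ be a smooth complete intersection of multiples of $L_2,\dots,L_d$. By weak Lefschetz, $v|_Z\ne0$, and the Gysin map to $Y$ is injective on $H^{\ge m+2}(Z)$. Hence $L_0^2v|_Z=0$, and $L_1v|_Z$ and $L_0v|_Z$ are proportional with the stated ratio. Both are non-zero by hard Lefschetz. \qed

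\begin{stz}\label{semifield}
The set $S$ is closed under addition and multiplication. The ring $\Sigma=S-S$ admits a homomorphism $\chi:\Sigma\to\R$.
\end{stz}

{\em Proof.} Let $\lambda,\mu\in S$ come from $(Y,v,L_0,L_1)$ and $(Y',u,M_0,M_1)$. Lemma \ref{cut} applies to $v\otimes u$ with $d=2$, and
$$\phi\big((L_i+M_j)(L_0+M_0)\big)=\lambda^i+\mu^j\qquad(i,j\in\{0,1\}).$$
Thus $(\lambda+\mu)/2$ and $(1+\lambda)/(1+\mu)$ lie in $S$. Every $s\in S$ has the form $\epsilon(1+\lambda)$ with $\lambda=(s-\epsilon)/\epsilon\in S$. So $S$ is closed under sums and quotients.

The rest is the standard argument for archimedean semirings \cite{Kr}. For $s\in S$ and large rational $c$ we have $c-s=cs(s^{-1}-c^{-1})\in S$. As $0\notin S$, the function $x\mapsto\inf\{c\in\Q\mid c-x\in S\}$ is finite and sublinear on $\Sigma$. By Hahn-Banach, there are $\Q$-linear maps $\chi:\Sigma\to\R$ with $\chi(1)=1$ and $\chi(S)\ge0$. They are strictly positive on $S$, and form a compact convex set. Take an extreme point $\chi$. If $s$ and $1-s$ lie in $S$, then $\chi(x)=\chi(sx)+\chi((1-s)x)$, and extremality forces $\chi(sx)=\chi(s)\chi(x)$. Such $s$ span $\Sigma$. \qed

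\medskip
We fix $\chi$ from now on.

\subsection{Cycles of higher codimension}

We next allow an arbitrary cycle in place of $L_1$. As in \cite{BG}, projective bundles turn Chern classes into divisors.

\begin{stz}\label{perturb}
Let $\dim Y=m+d$ with $d\ge1$. Let $L$ be ample, and let $\gamma\in H^{2d}(Y)$ be algebraic. Suppose that $0\neq v\in H^m(Y)$ satisfies $L^{d+1}v=0$ and $\gamma v=\lambda L^dv$. Then $\lambda\in\Sigma$.
\end{stz}

{\em Proof.} After rescaling, $L=c_1(\cO(1))$ and $\gamma={\rm ch}(\cE_1)-{\rm ch}(\cE_2)$ for vector bundles $\cE_1,\cE_2$. Let $\cE_3$ be the kernel of a surjection $\cO(-a_+)^r\to\cE_2$. Then $\cE_+=(\cE_1\oplus\cE_3)(a_+)$ has Chern character $r+\gamma e^{a_+L}$. Similarly we find $\cE_-$ with Chern character $r-\gamma e^{a_-L}$. We may take the same $r\ge2$ for both.

Let $\pi:\PP(\cE_+)\times_Y\PP(\cE_-)\to Y$ be the projection, and $\xi_\pm$ the relative hyperplane classes. All Chern classes of $\cE_\pm$ are polynomials in $L$ and $\gamma$. So the span of the classes
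$$L^i\xi_+^j\xi_-^{j'}v\qquad(0\le i\le d,\quad 0\le j,j'<r)$$
is stable under $L,\xi_+,\xi_-$. Its top degree part is a line. Thus Lemma \ref{cut} applies, with $e=d+2r-2$ in place of $d$ and with $\phi$ defined by $\pi_*(\alpha v)=\phi(\alpha)L^dv$.

Among the Segre classes of $\cE_\pm$ of positive degree, only the $d$-th can act non-trivially on $v$. It equals $\pm\kappa\gamma$ with $\kappa\in\Q^\times$. Therefore
$$\phi\big((L+\epsilon_+\xi_++\epsilon_-\xi_-)^e\big)=(\epsilon_+\epsilon_-)^{r-1}\big(b+b'\lambda(\epsilon_+^d-\epsilon_-^d)\big)$$
with $b,b'\in\Q^\times$. Choose a rational $\epsilon>0$ such that $A=L+\epsilon\xi_++\epsilon\xi_-$ is ample. The logarithmic derivative in $\epsilon_+$ at $\epsilon_+=\epsilon_-=\epsilon$ is
$$e\,\frac{\phi(\xi_+A^{e-1})}{\phi(A^e)}=\frac{r-1}{\epsilon}+\frac{d\,b'\epsilon^{d-1}}{b}\,\lambda .$$
The left side lies in $\Sigma$ by Lemma \ref{cut}, since $\xi_+=(cA+\xi_+)-cA$ is a difference of ample classes for large $c$. \qed

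\section{Positivity on the special fiber}

\subsection{Algebraic classes}

Let $L$ be ample on a variety $Y$ of dimension $n$, and let $\Lambda$ complete it to an $\mathfrak{sl}_2$-triple. The Weyl element $\star=e^Le^{-\Lambda}e^L$ acts by
$$\star L^ix=(-1)^i\frac{i!}{(s-i)!}L^{s-i}x\qquad(x\in H^{n-s}(Y)\text{ primitive}).$$
On $H^{2j}(Y)$ we define the symmetric form $(u,v)=(-1)^j\int u\cdot\star v$. Products are polarized by the sum of the given classes. Then $\star$ is multiplicative, and so is $(\ ,\ )$ on exterior products of classes of even degree.

\begin{stz}\label{algpos}
If $\zeta$ is algebraic, then $(\zeta,\zeta)\in\Sigma$ and $\chi(\zeta,\zeta)\ge0$.
\end{stz}

{\em Proof.} First suppose $L\zeta=0$. Then $\zeta=L^{n-2j}x$ with $x\in H^{2j}(Y)$ primitive, and $(\zeta,\zeta)$ is a positive rational multiple of $(-1)^j\int\zeta x$. We may assume $j\ge1$ and $x\neq0$. Let $Q=(\PP^1\times\PP^1)^j$, with $h$ the sum of the $2j$ fiber classes. Let $\theta$ be the product over the $j$ factors of the difference of the two rulings. Then $h\theta=0$ and $\int\theta^2=(-2)^j$. On $Y\times Q$ put
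$$A=L+h,\qquad\gamma=\zeta\otimes\theta\in H^{2n},\qquad v_1=x\otimes1,\qquad v_2=1\otimes\theta.$$
We have $A^{n+1}v_i=0$, $A^nv_1=\binom n{2j}\zeta\otimes h^{2j}$ and $A^nv_2=L^n\otimes\theta$. Hence $\gamma v_1=\alpha A^nv_2$ and $\gamma v_2=\beta A^nv_1$, where
$$\alpha=\frac{\int\zeta x}{\int L^n},\qquad\beta=\frac{(-2)^j}{\binom n{2j}\int h^{2j}}.$$
Let $\lambda^2=\alpha\beta$ and $v=\beta v_1+\lambda v_2\ne0$. Then $\gamma v=\lambda A^nv$, so $\lambda\in\Sigma$ by Proposition \ref{perturb}. As $(\zeta,\zeta)$ is a positive rational multiple of $\lambda^2$, this case is settled.

In general, take $m\ge n$ and let $h$ be the hyperplane class of $\PP^m$. The class $\zeta_m=\sum_i(-L)^i\zeta\otimes h^{m-i}$ on $Y\times\PP^m$ is killed by $L+h$, and
$$\frac{(\zeta_m,\zeta_m)}{m!}=\sum_{i=0}^n\frac{(L^i\zeta,L^i\zeta)}{i!\;m(m-1)\cdots(m-i+1)}.$$
The rational functions of $m$ on the right are linearly independent. So every $(L^i\zeta,L^i\zeta)$ is a rational combination of values of the left side, and lies in $\Sigma$. Now apply $\chi$ and let $m\to\infty$. \qed

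\subsection{Motivated classes}

The following variant of Andr\'e's notion \cite{An} is convenient.

\begin{Def}
A class $z\in H^{2j}(Y)$ is {\em motivated} if there is an algebraic class $y$ on some polarized variety such that $(y,y)\in\Q_{>0}$ and $y\otimes z$ is algebraic.
\end{Def}

Motivated classes contain the algebraic ones. They are stable under sums, products, pull-back and push-forward. Those on a point form a $\Q$-algebra $R\subset\Ql$.

\begin{thm}\label{motpos}
We have $R\subset\Sigma$. The operators $\Lambda$ and $\star$ are given by motivated classes. For every motivated class $z$ we have $\chi(z,z)\ge0$.
\end{thm}

{\em Proof.} For $c\in R$ write $c=(cy,y)/(y,y)$, and for general $z$ write $(z,z)=(y\otimes z,y\otimes z)/(y,y)$. The first and last assertions then follow from Proposition \ref{algpos}.

The K\"unneth projectors are algebraic \cite{KM}. So it remains to show that the inverse of $L^{n-a}:H^a(Y)\to U=H^{2n-a}(Y)$ is motivated. Regard this map as an algebraic class $q\in U\otimes U$, and put $b=\dim U$. Antisymmetrizing $q^{\otimes b}$ in its left and in its right factors gives an algebraic generator $y$ of $(\det U)^{\otimes2}\subset H(Y^{2b})$. Do the same with $q^{\otimes(b-1)}\otimes{\rm id}\otimes{\rm id}$, where the two copies of ${\rm id}\in U\otimes H^a(Y)$ supply the missing factors $U$. By Cramer's rule the result is a non-zero rational multiple of $y\otimes q^{-1}$, which is therefore algebraic.

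Finally, $(y,y)$ is a non-zero rational multiple of $\det(\star L^{n-a}\mid H^a(Y))^2$. The eigenvalues of $\star L^{n-a}$ lie in $\Q^\times$. Thus $(y,y)\in\Q^\times$, and it is positive by Proposition \ref{algpos}. \qed

\subsection{Polarized theories}

\begin{Def}
A {\em polarized theory} over $k$ is a tensor functor $W$ from Chow motives over $k$ to a graded semisimple abelian rigid tensor category $\cP$ with ${\rm End}(1)=\R$, such that:
\begin{enumerate}
\item[(P1)] the image $\LL$ of the Lefschetz motive has degree $2$, and for every variety $X$ we have $W^0(X)=1$ and $W^a(X)=0$ for $a<0$;
\item[(P2)] every object $U$ of degree $a$ is isomorphic to $U^\vee\otimes\LL^a$;
\item[(P3)] every ample class on a variety $X$ satisfies {\rm (HR)} on the ring $V(X)$, where $V^j(X)={\rm Hom}(\LL^j,W^{2j}(X))$.
\end{enumerate}
For $U$ of degree $a$ we put $\dim U=(-1)^a{\rm tr}({\rm id}_U)$.
\end{Def}

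Let $\cO\subset\Ql$ be the localization of $R$ at the kernel of $\chi$. Let $\cM$ be the category of pure motives over $\Fp$ defined by $\cO$-linear combinations of motivated correspondences. The functor $H$ is faithful on $\cM$. Extend scalars by $\chi:\cO\to\R$, divide by the radical of the trace pairing, and take the pseudo-abelian envelope. This gives a tensor functor $W:\cM\to\cP$. The use of such a numerical quotient as a cohomology theory goes back to Jannsen \cite{J} and Andr\'e and Kahn \cite{AK}.

\begin{stz}\label{special}
The functor $W$ defines a polarized theory over $\Fp$. After the usual change of signs, $\cP$ is Tannakian.
\end{stz}

{\em Proof.} The Hom spaces of $\cP$ are finite-dimensional, since Gram matrices have rank bounded by $\ell$-adic Betti numbers. Write an endomorphism $f$ of $W^a(Y)$ as $\sum c_iW(f_i)$. The characteristic polynomial of $\sum T_iH(f_i)$ has coefficients in $\cO[T_i]$. Specializing it, we see that the numbers $(-1)^a{\rm tr}(f^m)$ are the power sums of finitely many complex numbers. Hence nilpotent endomorphisms have trace zero, and dimensions are non-negative integers. The first fact puts the Jacobson radicals in the radical of the trace pairing, so $\cP$ is semisimple abelian as in \cite{J}. The second makes it Tannakian (\cite{D2}, Th\'eor\`eme 7.1).

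Condition (P1) is clear. By Theorem \ref{motpos}, $\mathfrak{sl}_2$ acts on $V(Y)$ and the form $(\ ,\ )$ is semidefinite there. It is non-degenerate, hence definite, which is (P3). Let $U\subset W^a(Y)$ be simple, with projector $e\in V^n(Y\times Y)$. Since $(e,e)\ne0$, the pairing $\int u\cdot\star v$ is non-zero on $U$. This gives (P2). \qed

\begin{lem}\label{rank}
For every morphism $f$ in $\cM$ we have $\rk\,W(f)\le\rk\,H(f)$. If equality holds, then $f=fg'f$ for some $g'$ in $\cM$.
\end{lem}

{\em Proof.} We may work in a single degree. Let $r=\rk\,W(f)$, and let $\sigma_r$ denote the $r$-th elementary symmetric function of the eigenvalues. By semisimplicity, $\sum c_iW(g_if)$ is an idempotent of rank $r$ for suitable $g_i$ in $\cM$ and $c_i\in\R$. Approximating the $c_i$ by rational numbers, we find $g$ with $\sigma_r(gf)\in\cO^\times$. So $\rk\,H(f)\ge r$.

If equality holds, then $H(gf)$ has rank $r$ and the same kernel as $H(f)$. Its characteristic polynomial is a power of $T$ times a polynomial $P\in\cO[T]$ of degree $r$ with $P(0)\in\cO^\times$. Then $f\,P(gf)=0$, which gives $g'$. \qed

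\section{Passing to the generic fiber}

Let $F$ and $k$ be as in section \ref{motives}, and let $W$ be a polarized theory over $k$. Given $X$ over $F$, apply $W$ to the weight complex of $\Psi h(X)$. Let $W_F^a(X)_w\in\cP$ be the part of degree $w$ in the $(a-w)$-th cohomology object, and call $w$ the weight. We obtain maps
$$N:W_F^a(X)_w\longrightarrow W_F^a(X)_{w-2}\otimes\LL.$$
By (M1), $W_F$ is a tensor functor to bigraded objects with such an operator. Call such an object $U$ {\em pure} if $N^r:U^a_{a+r}\to U^a_{a-r}\otimes\LL^r$ is an isomorphism for all $a$ and all $r\ge0$. The pure objects are the graded $\mathfrak{sl}_2$-modules in $\cP$. They form a semisimple tensor category $\cP_F$, graded by $a$, which satisfies (P2).

\begin{thm}\label{generic}
The functor $W_F$ takes values in $\cP_F$, and is a polarized theory over $F$.
\end{thm}

The proof takes up sections \ref{purity}--\ref{hr}. We write $V^j(X)$ for the space of maps $\LL^j\to W_F^{2j}(X)_{2j}$ killed by $N$. Pull-back along an alteration is split injective on $W_F$ and on $V$.

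We will use the following remark twice. In a semisimple category satisfying (P2), an object with an operator like $N$ or $L$ is a sum of {\em strings} $U,U\otimes\LL,\dots,U\otimes\LL^r$ with $U$ simple. The center of such a string is $\deg U+r$. By (P2) and the Clebsch-Gordan rule:
\begin{equation}\label{square}
\text{the square of a string of center $c$ has the one-term string $\LL^c$ as a summand.}
\end{equation}

\subsection{Purity}\label{purity}

Let $X$ be semistable of dimension $n$, with special fiber $Y$ and relatively ample class $L$. Define $W^a(Y)_w$ from the weight complex of $h(Y)$. The cohomology of $h_Y(\cX)$ in total degree $a+1$ has weights $\ge a+1$. So (M3) shows that
\begin{equation}\label{onto}
W^a(Y)_w\longrightarrow\ker N\cap W^a_F(X)_w\quad\text{is surjective for }w\le a.
\end{equation}
In particular there is a surjective ring homomorphism
$$B:=\ker\big(\rho:V(Y^{(1)})\to V(Y^{(2)})\big)\big/\,{\rm im}(i^*i_*)\longrightarrow V(X).$$

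We now apply the theorem of Guill\'en and Navarro Aznar (\cite{GNA}, \S4), as is done in \cite{BGS}. Since $L$ satisfies (HR) on all $V(Y^{(m)})$, Steenbrink's complex formed from these spaces is a polarized bigraded Lefschetz module for $(N,L)$. Their theorem says that its cohomology is again one. The kernel of $N$ in the central weight of this cohomology is $B$. Thus {\em the pairing $\int_{Y^{(1)}}xy$ is perfect on $B$, and $L$ satisfies {\rm (HR)} on $B$.}

The space $B^n$ is dual to $B^0=\R$, and $\int_X$ and $\int_{Y^{(1)}}$ agree on $L^n$. So $B\to V(X)$ respects the pairings, and is an isomorphism.

Now let $X$ be arbitrary, and suppose $W_F^a(X)$ has an $N$-string of center $c\ne a$. By Poincar\'e duality we may assume $c>a$. Put $r=2(c-a)$, and let $E$ be a Tate curve over $F$. Its strata have Tate motives, so $W_F^1(E)$ can be read off from $H^1(E)$: it is a string with weights $0$ and $2$. By (\ref{square}),
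$$W_F^{2a}(X^2)\otimes W^1_F(E)^{\otimes r}\subset W_F^{2c}(X^2\times E^r)$$
contains a string of length $r+1$ with lowest term $\LL^c$. This gives a non-zero element of $V^c$ which lies in the image of $N$. Its pull-back to a semistable alteration $X'$ is non-zero. It is also orthogonal to $V(X')$, because $N$ is a derivation. This contradicts the perfectness just proved. Hence $W_F(X)$ is pure.

By purity, $\ker N$ has weights $\le a$ in degree $a$. So (P1) follows from (\ref{onto}), applied to an alteration.

\subsection{Hard Lefschetz}

We prove (P3) by induction on $n=\dim X$, for all real ample classes, that is, positive real combinations of ample line bundles. The difficulty is that an ample class need not stay ample on an alteration.

Let $2j<n$ and $x\in V^j(X)$, and suppose $L^{n-2j}x=0$ for some real ample $L$. Given a smooth divisor $D_1$, write $L=\sum c_iD_i$ with $c_i>0$ and $D_i$ smooth. Each $x|_{D_i}$ is primitive, and
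$$\sum c_i\int_{D_i}L^{n-1-2j}x^2=0.$$
By induction all terms have the same sign. Hence {\em $x$ vanishes on every smooth divisor.}

We claim that $g^*x=0$ for every morphism of varieties $g:Z\to X$ with $\dim g(Z)<n$. We use induction on $\dim g(Z)$. By Bertini's theorem there is a hypersurface $D\supset g(Z)$ whose singular locus $T$ is a proper closed subset of $g(Z)$. Choose an embedded resolution $\tilde X\to X$ of $D$, by blow-ups with smooth centers over $T$. By induction, $x$ vanishes on every exceptional divisor. So its pull-back is killed by all divisor classes of $\tilde X$. By the previous paragraph, applied to $\tilde X$, it vanishes on the strict transform $\tilde D$. Some modification of $Z$ maps to $\tilde D$, and the claim follows.

Apply the claim to a smooth divisor in a multiple of the polarization of a semistable alteration $X'$. It shows that this polarization kills $x$. It satisfies (HL) by section \ref{purity}, so $x=0$. This proves (HL) in dimension $n$.

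\subsection{The Hodge-Riemann relations}\label{hr}

Call an $n$-dimensional variety {\em positive} if (HR) holds for one ample class. By continuity it then holds for all. This interplay of (HL) and (HR) is borrowed from \cite{Mc} and \cite{dCM}. Semistable varieties are positive.

\begin{lem}\label{up}
The blow-up $\tilde X$ of a positive variety $X$ along a subvariety $i:Z\to X$ is positive.
\end{lem}

{\em Proof.} Let $c\geq2$ be the codimension of $Z$, and let $-e$ be the exceptional class. Then $V(\tilde X)=V(X)\oplus\bigoplus_{b=1}^{c-1}V(Z)e^b$, with the relation
$$ue^c=-i_*u-\sum_{b=1}^{c-1}c_b(N_{Z/X})\,ue^{c-b}.$$
Rescale the summand $V(Z)e^b$ by $\epsilon^{b-c/2}$. As $\epsilon\to0$, the pairing and the operator $L+\epsilon e$ converge to those of the orthogonal sum of $V(X)$ and $V(Z\times\PP^{c-2})$, the latter shifted by one and with its pairing negated. The limit satisfies (HR) by induction, and (HR) is open. \qed

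\begin{lem}\label{down}
Let $X'\to X$ be an alteration with $X'$ positive, and let $L$ be ample on $X$. Suppose $X'$ has an ample class $A=cL+\sum c_iE_i$, where each prime divisor $E_i$ maps into a smooth subvariety $Z_i\subsetneq X$. Then $X$ is positive.
\end{lem}

{\em Proof.} Let $s=n-2j\ge0$, and let $x\in V^j(X)$ satisfy $L^{s+1}x=0$. Since $(j-1)+(j+s)\ge\dim Z_i$, the map $L^{s+1}:V^{j-1}(Z_i)\to V^{j+s}(Z_i)$ is surjective. Pulling back to a resolution of $E_i$ and pushing forward to $X'$, we get $E_iL^sx\in L^{s+1}V^j(X')$. Hence $AL^sx\in L^{s+1}V^j(X')$.

By Lemma \ref{descent}, $A$ maps degree $j-1$ onto degree $j$ in $V(X')/\ker L^{s+1}$. So there is $y\in V^{j-1}(X')$ with
$$AL^s(x-Ly)=0,\qquad\text{and consequently}\qquad AL^{s+2}y=0.$$
As $L^{s+1}x=0$, we have on $X'$
$$(-1)^j\int L^sx^2=(-1)^j\int L^s(x-Ly)^2+(-1)^{j-1}\int L^{s+2}y^2.$$
Both terms on the right are $\ge0$, by Lemma \ref{descent} for the exponents $s$ and $s+2$. The form on the primitive classes of $X$ is non-degenerate by (HL), so it is definite. \qed

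\medskip
Now let $\pi:X'\to X$ be a semistable alteration, and let $T$ be the image of a very ample divisor of $X'$. Choose a sequence of smooth blow-ups $X_1\to X$ with centers over $T$, such that the preimage of $T$ has simple normal crossings. Choose a sequence of smooth blow-ups $X_1'\to X'$ with centers over $T$, such that $X_1'$ maps to $X_1$. Then $X_1'$ is positive by Lemma \ref{up}, and it has an ample divisor supported over $T$. So $X_1$ is positive by Lemma \ref{down}. The same lemma, applied to each blow-up in turn, shows that $X$ is positive. This proves Theorem \ref{generic}. \qed

\subsection{Consequences}

In this subsection $W$ is any polarized theory over a field of characteristic zero. An $L$-string in $W(X)$ with center different from $\dim X$ would, by (\ref{square}), contradict (HL) for $V(X\times X)$. So hard Lefschetz holds for $W(X)$ itself.

\begin{stz}\label{weak}
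If $i:D\to X$ is a smooth ample divisor, then $i^*:W^a(X)\to W^a(D)$ is an isomorphism for $a<\dim D$.
\end{stz}

{\em Proof.} Let $L=[D]$ and $s=\dim D-a\ge1$. By hard Lefschetz on $X$,
$$W^a(D)=i^*W^a(X)\oplus U,\qquad U=\ker(i_*L^s),$$
and $i^*$ is injective. By induction on $a$ and duality, $i_*$ is injective on $W^{a+2s+2}(D)$. Hence $L^{s+1}U=0$.

If $U\ne0$, then (P2) gives a non-zero $\theta\in V^a(D\times D)$ which factors through $U\otimes U$. It is killed by $L_1^{s+1}$ and $L_2^{s+1}$, where the subscripts refer to the two factors. The class $\theta'=(i\times1)_*\theta\in V^{a+1}(X\times D)$ is killed by $L_1^s$ and $L_2^{s+1}$. So both are primitive for $L_1+L_2$. With $\tau=\int\theta^2L_1^sL_2^s$, we have
$$\int\theta^2(L_1+L_2)^{2s}=\binom{2s}{s}\tau,\qquad\int\theta'^2(L_1+L_2)^{2s-1}=\binom{2s-1}{s}\tau.$$
Now (HR) gives both $(-1)^a\tau>0$ and $(-1)^{a+1}\tau\ge0$, which is absurd. \qed

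\begin{lem}\label{fixed}
Let $i:Z\to Y$ be a smooth connected fiber of a morphism from a variety onto a curve, and let $L$ be ample on $Y$. Then $I=i^*V(Y)$ is stable under the operator $\Lambda$ of $Z$, and $\ker i^*$ is the annihilator of $[Z]$.
\end{lem}

{\em Proof.} Let $d=\dim Z$. The graded $\R[L]$-module $J=i_*V(Z)$ is dual to $I$. It is totally isotropic, because the normal bundle of $Z$ is trivial. Decompose $J$ into strings, and consider one in degrees $j,\dots,j+r$.

By (HL) on $Y$ we have $2j+r\ge d+1$. Equality would make its generator primitive and isotropic, against (HR). The dual string of $I$ begins in degree $d+1-j-r$, so (HL) on $Z$ gives $2j+r\le d+2$. Thus $2j+r=d+2$, which means that $I$ is generated by primitive classes of $Z$. So $I$ is stable under $\Lambda$, and by (HR) the pairing is non-degenerate on it. Hence $i^*x=0$ if and only if $\int_Yxx'[Z]=0$ for all $x'$. \qed

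\begin{stz}\label{deform}
The numbers $\dim W^a(X_b)$ are constant in a smooth projective family $\cX\to B$ over a connected base.
\end{stz}

{\em Proof.} We may assume that $B$ is open in a smooth projective curve $C$. Choose a projective compactification of $\cX$ over $C$, with ample class $L$. Compactify $\cX\times_B\cX$ in its fiber square, and resolve by blow-ups over $C\setminus B$. We get $Y\to C$ with fibers $Z_b=X_b\times X_b$ for $b\in B$. Each class $c_1L_1+c_2L_2$ with $c_i\in\Q_{>0}$ on these fibers is the restriction of an ample class on $Y$.

Since $V^1(C)=\R$, the class $[Z_b]$ is independent of $b$. So Lemma \ref{fixed} identifies the images $I_b\subset V(Z_b)$ with each other. These identifications respect products, $\int$, the classes $L_1,L_2$, and the diagonal $\Delta$. They therefore commute with the operator $\Lambda$ of $c_1L_1+c_2L_2$, which is $\Lambda_1/c_1+\Lambda_2/c_2$ and preserves $I_b$. Hence they commute with $\Lambda_1$, and with $[L_1,\Lambda_1]$, which measures the degree in the first factor. So the K\"unneth components $\Delta_a$ lie in $I_b$ and correspond to each other. Finally, $\int\Delta_a\Delta=(-1)^a\dim W^a(X_b)$. \qed

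\section{The main theorem}

Let $W$ now denote both the theory of Proposition \ref{special} and the theory over $\Qp$ which it induces.

\subsection{The integers $t_a$}

For $X$ over $\Qp$, let $C(X)$ be the image in $\cM$ of the weight complex of $\Psi h(X)$. Let $C^a_w$ be its part of weight $w$ and total degree $a$. Its cohomology is $\gr_wH^a(X)$ after applying $H$, and $W^a(X)_w$ after applying $W$. For $d:C^a_w\to C^{a+1}_w$ put
$$t_a^w=\rk\,H(d)-\rk\,W(d),\qquad t_a(X)=\sum_wt_a^w.$$
These integers are non-negative by Lemma \ref{rank}. We have $\dim W^a(X)_w=\dim\gr_wH^a(X)+t^w_{a-1}+t^w_a$, and so
\begin{equation}\label{betti}
\dim W^a(X)=\dim H^a(X)+t_{a-1}(X)+t_a(X).
\end{equation}
This determines the $t_a$ recursively. The definition makes sense for any Chow motive, and it is additive. A motive is strict if and only if its two total Betti numbers agree.

\subsection{Proof of Theorem \ref{main}}

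(a) Represent $N^r$ by a chain map from $C_{a+r}$ to a twist of $C_{a-r}$. Define $\Phi(x,y)=(dx,N^rx+dy)$ on $C^a_{a+r}\oplus C^{a-1}_{a-r}$. In either realization, the rank of $N^r$ on cohomology in degree $a$ is
$$\rk\,\Phi-\rk\,(d\mid C^a_{a+r})-\rk\,(d\mid C^{a-1}_{a-r}).$$
For $W$ this equals $\dim W^a(X)_{a+r}$, by purity. So by Lemma \ref{rank} the $\ell$-adic rank is at least
$$\dim W^a(X)_{a+r}-t_a^{a+r}-t_{a-1}^{a-r}\ \ge\ \dim\gr_{a+r}H^a(X)-t_{a-1}^{a-r}.$$
Summing over $r$ gives $\delta_a\le t_{a-1}$.

\smallskip
(b), (c) These follow from (\ref{betti}), Poincar\'e duality, and Propositions \ref{deform} and \ref{weak}.

\smallskip
(d) We first claim that $\rk\,W(f)\ge\rk\,H(f)$ for every morphism $f$ between sums of twisted motives of strict varieties over $\Qp$. If $Z$ is strict, Lemma \ref{rank} splits all differentials of $C(Z)$, so we may take them to be zero. The hard Lefschetz maps of $C(Z)$ are isomorphisms under both $H$ and $W$. By the same lemma they are invertible in $\cM$. Thus $\star$ acts on $C(Z)$.

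Embed $\Qp$ in $\mathbb C$, and let $f^\dagger$ be the adjoint of $f$ for the polarizations of Hodge structures given by $\pm\star$. It is built from $\star$ and the transpose of $f$, so it comes from $\cM$. Let $r=\rk\,H(f)$. By Hodge theory, $\sigma_r(f^\dagger f)$ is a non-zero {\em rational} number. It is therefore not killed by $\chi$, and the claim follows.

Let $t$ be a local parameter at the degenerate fiber. Let $F$ be an algebraic closure of $\Qp(\!(t)\!)$, and $X_\eta$ the resulting fiber over $F$. We apply Theorem \ref{generic} a second time, now with $k=\Qp$, and obtain a polarized theory $W_F$. The varieties $X_\eta$ and $X\otimes F$ are fibers of one smooth family over $F$. By (M3) and Proposition \ref{deform},
$$\dim W(X)=\dim W_F(X\otimes F)=\dim W_F(X_\eta).$$
The right side is the dimension of the cohomology of $W(P)$, where $P$ is the weight complex of $\Psi h(X_\eta)$. Likewise $\dim H(X)$ is the dimension of the cohomology of $H(P)$. The terms of $P$ are built from the strata, which are strict. So the claim gives $\dim W(X)\le\dim H(X)$, and $X$ is strict.

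\smallskip
(e) The statement on products follows from the K\"unneth formula. Suppose $X$ is semistable and that homological and numerical equivalence agree on products of strata. Then the homological motives generated by the strata form a semisimple category \cite{J}. So $C(X)$ splits, and $X$ is strict. For a smooth model, $C(X)$ has a single term.

It remains to show that $t_0=t_1=0$ for every $X$; by duality this settles curves and surfaces. We may assume $X$ semistable, with special fiber $Y$. By (P1), $t_0=0$. By purity and (\ref{onto}),
$$\dim W^1(X)\le2\dim W^1(Y)_0+\dim W^1(Y)_1.$$
The terms on the right are computed from the motives $h^0$ and $h^1$ of the strata. These form semisimple categories, by Poincar\'e reducibility, so the terms equal their $\ell$-adic analogues. Since $H^1(Y)$ injects into $H^1(X)$, the right side is at most $2\dim\gr_0H^1(X)+\dim\gr_1H^1(X)=\dim H^1(X)$. Thus $t_1=0$. \qed

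\subsection{Proof of Corollary \ref{class}}

We check that the four operations preserve strictness. For (3) and (4) this is part of the theorem. Those in (1) produce summands of sums of twists of strict motives.

For (2), let $Z\subset X$ be the zero locus of a section of an ample bundle $\cE$ of rank $r$. The section defines a smooth ample divisor $D\subset\PP(\cE)$, which is strict if $X$ is. It contains $\PP(\cE|_Z)$ with codimension $r-1$. On each fiber over $Z$ the normal bundle is $\Omega^1_{\PP^{r-1}}(1)$, whose top Chern class has degree $(-1)^{r-1}$. So this correspondence between $Z$ and $D$, composed with its transpose, is $\pm{\rm id}_Z$. Hence a twist of $h(Z)$ is a summand of $h(D)$. \qed

\section{Examples}

\subsection{Subvarieties of Shimura varieties}

Let $Sh$ be a quotient of Drinfeld's upper half space by a sufficiently small cocompact discrete group, for instance a component of a unitary Shimura variety with $p$-adic uniformization. It is semistable and its strata have Tate motives (see \cite{I}), so it is strict. Abelian varieties are strict, being images of products of curves. Hence the conjecture holds for every smooth complete intersection of ample divisors in
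$$Sh\times A\times S_1\times\cdots\times S_m\times G,$$
where $A$ is an abelian variety, the $S_i$ are arbitrary surfaces, and $G$ has a smooth projective model. It also holds for all smooth projective deformations of such an intersection. No condition is imposed on its reduction.

{\em Remark.} The theorem of \cite{Sch} allows set-theoretic complete intersections. We do not recover that case.

\subsection{Smoothings}

Let $Y_1,Y_2$ be strict Fano varieties, of any dimension $\ge 3$, containing the same smooth anticanonical divisor $D$. Blow up $Y_1$ along a smooth member of $|N_{D/Y_1}\otimes N_{D/Y_2}|$, and glue the result to $Y_2$ along $D$. Both $D$ and the center are strict by Theorem \ref{main}(c). So any Calabi-Yau variety obtained as a projective semistable smoothing of this union satisfies the conjecture. The same is true of its deformations and of their smooth ample divisors.

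\subsection{Low degrees}

Since $t_0=t_1=0$, smooth blow-ups do not change $t_2$ and $t_3$. Suppose $X$ receives a dominant rational map from a strict variety. Resolving the map gives $t_a(X)=0$ for $a\le3$. Thus the conjecture holds for $H^a(X)$ with $a\le4$, and $X$ is itself strict if $\dim X\le4$.

\begin{thebibliography}{GNA}

\bibitem[An]{An} Y. Andr\'e, {\em Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES {\bf 83} (1996).

\bibitem[AK]{AK} Y. Andr\'e, B. Kahn, {\em Construction inconditionnelle de groupes de Galois motiviques}, C. R. Math. Acad. Sci. Paris {\bf 334} (2002).

\bibitem[Ao]{Ao} K. Aoki, {\em The weight complex functor is symmetric monoidal}, Adv. Math. {\bf 368} (2020).

\bibitem[Ay]{Ay} J. Ayoub, {\em La r\'ealisation \'etale et les op\'erations de Grothendieck}, Ann. Sci. \'ENS {\bf 47} (2014).

\bibitem[BGV]{BGV} F. Binda, M. Gallauer, A. Vezzani, {\em Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.

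\bibitem[BG]{BG} S. Bloch, D. Gieseker, {\em The positivity of the Chern classes of an ample vector bundle}, Invent. Math. {\bf 12} (1971).

\bibitem[BGS]{BGS} S. Bloch, H. Gillet, C. Soul\'e, {\em Algebraic cycles on degenerate fibers}, in: Arithmetic Geometry (Cortona, 1994), Cambridge Univ. Press, 1997.

\bibitem[Bo]{Bo} M. Bondarko, {\em Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory {\bf 6} (2010).

\bibitem[Ca]{Ca} E. Cattani, {\em Mixed Lefschetz theorems and Hodge-Riemann bilinear relations}, IMRN (2008); arXiv:0707.1352.

\bibitem[dCM]{dCM} M. de Cataldo, L. Migliorini, {\em The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'ENS {\bf 35} (2002).

\bibitem[D1]{D1} P. Deligne, {\em La conjecture de Weil II}, Publ. Math. IH\'ES {\bf 52} (1980).

\bibitem[D2]{D2} P. Deligne, {\em Cat\'egories tannakiennes}, in: The Grothendieck Festschrift II, Birkh\"auser, 1990.

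\bibitem[GH]{GH} U. G\"ortz, T. Haines, {\em The Jordan-H\"older series for nearby cycles on some Shimura varieties and affine flag varieties}, arXiv:math/0402143.

\bibitem[GNA]{GNA} F. Guill\'en, V. Navarro Aznar, {\em Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. {\bf 61} (1990).

\bibitem[IZ]{IZ} K. Ito, H. Zou, {\em Semisimplicity, purity and Mumford-Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.

\bibitem[I]{I} T. Ito, {\em Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. {\bf 159} (2005).

\bibitem[J]{J} U. Jannsen, {\em Motives, numerical equivalence, and semi-simplicity}, Invent. Math. {\bf 107} (1992).

\bibitem[dJ]{dJ} A. J. de Jong, {\em Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES {\bf 83} (1996).

\bibitem[KM]{KM} N. Katz, W. Messing, {\em Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. {\bf 23} (1974).

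\bibitem[Kr]{Kr} J.-L. Krivine, {\em Anneaux pr\'eordonn\'es}, J. Analyse Math. {\bf 12} (1964).

\bibitem[Mc]{Mc} P. McMullen, {\em On simple polytopes}, Invent. Math. {\bf 113} (1993).

\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, {\em \"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. {\bf 68} (1982).

\bibitem[Sa]{Sa} M. Saito, {\em Monodromy filtration and positivity}, arXiv:math/0006162.

\bibitem[Sch]{Sch} P. Scholze, {\em Perfectoid spaces}, Publ. Math. IH\'ES {\bf 116} (2012).

\bibitem[We]{We} P. Wear, {\em Perfectoid covers of abelian varieties and the weight-monodromy conjecture}, arXiv:2303.05610.

\end{thebibliography}

\end{document}
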